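\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Non-existence of suitable weak solutions]{Suitable weak
  solutions to the Navier--Stokes equations need not exist in
  dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q30, Secondary: 35A01, 35D30, 76W05.}

\keywords{Navier--Stokes equations, suitable weak solution, local
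  energy inequality, high dimensions, Hall-MHD}

\begin{abstract}
  We show that the existence theorem of Caffarelli, Kohn, and
  Nirenberg for suitable weak solutions is false in every dimension
  $n\geq5$. On the torus with $n\geq6$ and no force, for generic
  initial data of finite energy, no Leray--Hopf solution is suitable
  up to the initial time. For every $n\geq5$ there are arbitrarily
  small forces in the energy class for which the Leray--Hopf solution
  starting from rest is unique and is not suitable in any open set.
  The same holds in three dimensions for the dissipation
  $(-\Delta)^\alpha$ with $\alpha<3/4$, and for Hall-MHD. In each case
  the cubic term of the local energy inequality fails to be locally
  integrable.
\end{abstract}

\maketitle

\section{Introduction}
We give a negative answer, in all dimensions $n\geq5$, to the question
whether the Navier--Stokes equations always have a \emph{suitable weak
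  solution}.

Let $\Omega$ be $\R^n$ or the torus $\T^n=(\R/2\pi\Z)^n$, and let
$0<\alpha\leq1$. We study the Cauchy problem
\begin{equation}
  \label{eq:nse}
  \begin{aligned}
    \partial_tu+(-\Delta)^\alpha u+(u\cdot\nabla)\,u+\nabla p&=f
    &&\text{in }(0,T)\times\Omega,\\
    \dive u&=0&&\text{in }(0,T)\times\Omega,\\
    u(0)&=u_0&&\text{in }\Omega.
  \end{aligned}
\end{equation}
Our main interest is in the classical case $\alpha=1$. Leray--Hopf weak
solutions exist in every dimension. The partial regularity theory of
Scheffer~\cite{Sch77} and of Caffarelli, Kohn, and
Nirenberg~\cite{CKN} needs more, namely the \emph{local energy
  inequality}
\begin{equation}
  \label{eq:lei}
  \begin{aligned}
    2\iint|\nabla u|^2\varphi\leq{}&\int|u_0|^2\varphi(0)
    +\iint|u|^2(\partial_t\varphi+\Delta\varphi)\\
    &+\iint|u|^2u\cdot\nabla\varphi+2\iint p\,u\cdot\nabla\varphi
    +2\int\langle f,u\varphi\rangle
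  \end{aligned}
\end{equation}
for all non-negative test functions $\varphi$. For $n=3$ it is proved
in~\cite{CKN} that for every $u_0\in L^2$ and $f\in L^2(0,T;H^{-1})$
some weak solution satisfies~\eqref{eq:lei}, initial time included.

Much less is known in higher dimensions. Partial regularity for $n=4$
was studied by Scheffer~\cite{Sch78}, Dong and Du~\cite{DD}, Dong and
Gu~\cite{DG}, and Wang and Wu~\cite{WW}. B.~Wu~\cite{Wu} constructed
four-dimensional solutions satisfying local energy inequalities with
additional concentration measures. For $n\geq5$ there are positive
results for special data, such as the self-similar solutions
of~\cite{LZZ}. To our knowledge, existence for general data had been
neither proved nor disproved for any $n\geq4$. The situation is similar
in two three-dimensional models. For fractional dissipation, the theory
of Tang and Yu~\cite{TY} requires $\alpha>3/4$. For Hall-MHD, Chae and
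Wolf~\cite{CW} treat solutions depending on two space variables.

The known proofs stop because the energy controls $u$ only in
$L^{2(n+2\alpha)/n}$ in space-time, and this exponent is below $3$ when
$n>4\alpha$. That alone does not rule out suitable solutions, for two
reasons. First, the nonlinearity may destroy concentrated structures.
An eddy of size $r$ and energy $E$ which breaks down after a bounded
number of turnover times contributes only about $rE$ to $\iint|u|^3$.
Second, weak solutions need not be unique, and a well chosen
approximation might select a better one. To disprove existence one needs
structures which survive for $1/r$ turnover times or more, and one has to
show that \emph{every} Leray--Hopf solution contains them.

Our first result concerns the unforced equations. The notation and the
notions of solution are fixed in Section~\ref{sec:pre}.
\begin{theorem}
  \label{thm:data}
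  Let $n\geq6$, $\Omega=\T^n$, $\alpha=1$ and $f=0$. There is a dense
  $G_\delta$ set $\mathcal G\subset L^2_\sigma(\T^n)$ such that, if
  $u_0\in\mathcal G$, every Leray--Hopf solution of~\eqref{eq:nse}
  satisfies
  \begin{equation}
    \label{eq:initial}
    \int_0^\tau\int_{D}|u|^3\,dx\,dt=+\infty\qquad
    \text{for every $\tau\in(0,T]$ and every ball $D$}.
  \end{equation}
  In particular, none of them is suitable up to the initial time.
\end{theorem}
With a force we reach the full range $n>4\alpha$, and the failure can
be placed at positive times.
\begin{theorem}
  \label{thm:force}
  Let $n\geq2$, $0<\alpha\leq1$ and $n>4\alpha$, let $\Omega$ be $\T^n$
  or $\R^n$, and let $u_0=0$. There are divergence-free forces $f$,
  arbitrarily small in $L^1(0,T;L^2)\cap L^2(0,T;H^{-\alpha})$, such
  that:
  \begin{enumerate}
  \item[1)] problem~\eqref{eq:nse} has exactly one Leray--Hopf solution
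    $u$;
  \item[2)] $u\in C([0,T];L^2)$ and $u$ satisfies the energy equality;
  \item[3)] $u\notin L^3(O)$ for every non-empty open set
    $O\subset(0,T)\times\Omega$.
  \end{enumerate}
  In particular, no Leray--Hopf solution is suitable in any non-empty
  open set. If $n>10\alpha$, the force can also be taken arbitrarily
  small in $L^2((0,T)\times\Omega)$.
\end{theorem}
\begin{theorem}
  \label{thm:generic}
  Let $n$, $\alpha$ and $\Omega$ be as in Theorem~\ref{thm:force}. For
  all pairs $(u_0,f)$ in a dense $G_\delta$ subset of
  $L^2_\sigma\times L^2(0,T;H^{-\alpha}_\sigma)$, every Leray--Hopf
  solution satisfies~\eqref{eq:initial}.
\end{theorem}
These two theorems cover all $n\geq5$ when $\alpha=1$, and all
$\alpha<3/4$ when $n=3$. The condition $n>4\alpha$ is sharp, since
otherwise every Leray--Hopf solution is locally in $L^3$.

The last result concerns the three-dimensional Hall-MHD system
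\begin{equation}
  \label{eq:hall}
  \begin{aligned}
    \partial_tu-\Delta u+(u\cdot\nabla)\,u+\nabla p&=J\times B+f,\\
    \partial_tB-\Delta B+\curl\big((J-u)\times B\big)&=g,\\
    \dive u=\dive B=0,\qquad J&=\curl B.
  \end{aligned}
\end{equation}
In its local energy balance, the Hall effect contributes the flux
$(J\times B)\times B$.
\begin{theorem}
  \label{thm:hall}
  Let $\Omega$ be $\T^3$ or $\R^3$. There are divergence-free forces
  $f,g$, arbitrarily small in $L^1(0,T;L^2)\cap L^2(0,T;H^{-1})$, such
  that~\eqref{eq:hall} with zero initial data has exactly one
  Leray--Hopf solution. This solution satisfies the energy equality,
  and $(J\times B)\times B$ is not integrable on any non-empty open
  subset of $(0,T)\times\Omega$.
\end{theorem}
\begin{remark}
  We point out what is not proved. The existence of suitable weak
  solutions for $n=4$ is not decided here. Without a force we treat only
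  the torus with $n\geq6$, and only neighbourhoods of the initial time.
  Finally, the obstruction we find is the divergence of the cubic
  integral in~\eqref{eq:lei}. We make no claim about weaker versions
  of~\eqref{eq:lei} in which that term is defined by a limiting
  procedure.
\end{remark}

The main step toward Theorem~\ref{thm:data} is
Proposition~\ref{prop:jet}. It says that a thin fast jet of small
energy, superposed on a given trigonometric polynomial, runs around the
torus any prescribed number of times without breaking down. For a jet of
radius $r$ this takes of order $1/r$ turnover times, so the standard
stability estimate loses a factor $e^{C/r}$. We avoid this loss with
anisotropic norms which are analytic along the jet. The shrinking
analytic weight is a variant of the method of Foias and Temam~\cite{FT}.
Its use for flows varying slowly in one direction follows Chemin,
Gallagher, and Paicu~\cite{CGP}; see also~\cite{PZZ}. The forced results
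use Gavrilov's compactly supported steady Euler flow~\cite{Gav,CLV}
instead of jets.

To pass from smooth solutions to all weak solutions we combine
weak-strong stability~\cite{Ser,DS} with very fast approximation.
Galeati~\cite{Gal} used this device to prove generic well-posedness of
the 2D Euler equations. Baire category was applied to the integrability
of three-dimensional Leray--Hopf solutions by Lindberg~\cite{Lin}.
Unique Leray--Hopf solutions with singularities produced by rough forces
were constructed, for $n=3$ and $\alpha=1$, by Galdi and
Gazzola~\cite{GG}.

\medskip
\textbf{Plan of the paper.} Section~\ref{sec:pre} contains the
definitions and two preliminary lemmas. The a priori estimates for thin
jets are in Section~\ref{sec:jet}. We prove
Theorems~\ref{thm:data}--\ref{thm:generic} in Section~\ref{sec:proofs}
and Theorem~\ref{thm:hall} in Section~\ref{sec:hall}.

\section{Notation and preliminaries}
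\label{sec:pre}
The subscript $\sigma$ on a function space denotes its divergence-free
elements, and $\PP$ is the Leray projection. We write $\|\cdot\|_q$ for
the norm of $L^q$, and $(\cdot,\cdot)$ for the scalar product of $L^2$.
We set $\Lambda=(-\Delta)^{1/2}$ and
$H^\infty_\sigma=\bigcap_kH^k_\sigma$. A \emph{regular field} on $[0,T]$
is a function belonging to $C^1([0,T];H^k_\sigma)$ for every $k$. The
energy norm is
\begin{equation*}
  \|z\|_{\mathcal E}=\sup_{0\leq t\leq T}\|z(t)\|_2
  +\|z\|_{L^2(0,T;H^\alpha)}.
\end{equation*}

\subsection{Leray--Hopf and suitable weak solutions}
For~\eqref{eq:nse} let
\begin{equation*}
  b(u,U)=\int_\Omega u\otimes u:\nabla U\,dx .
\end{equation*}
For~\eqref{eq:hall} the unknown and the force are pairs, $\alpha=1$, and
\begin{equation*}
  b\big((u,B),(U,C)\big)=\int_\Omega(u\otimes u-B\otimes B):\nabla U
  -\big((\curl B-u)\times B\big)\cdot\curl C\,dx .
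\end{equation*}
In both cases $b$ is quadratic in its first argument and linear in the
second. For $U\in H^\infty_\sigma$ and $z\in H^\alpha_\sigma$ we have
\begin{equation}
  \label{eq:b}
  b(U,U)=0,\qquad
  |b(z,U)|\leq c\|\nabla U\|_\infty\|z\|_2\|z\|_{H^\alpha},
\end{equation}
and $b(U,z)=-(N(U),z)$ for some $N(U)\in H^\infty_\sigma$.
For~\eqref{eq:nse}, $N(U)=\PP((U\cdot\nabla)\,U)$.

\begin{definition}
  Let $u_0\in L^2_\sigma$ and $f\in L^2(0,T;H^{-\alpha}_\sigma)$. A
  Leray--Hopf solution is a function
  $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^\alpha)$ such that, for every
  $t\in[0,T]$ and every regular field $U$,
  \begin{gather*}
    (u(t),U(t))-(u_0,U(0))=\int_0^t(u,\partial_tU)
    -(\Lambda^\alpha u,\Lambda^\alpha U)+b(u,U)+\langle f,U\rangle\,ds,\\
    \tfrac12\|u(t)\|_2^2+\int_0^t\|\Lambda^\alpha u\|_2^2\,ds
    \leq\tfrac12\|u_0\|_2^2+\int_0^t\langle f,u\rangle\,ds.
  \end{gather*}
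\end{definition}
The energy inequality is required only from $t=0$. Our negative results
therefore apply also to the narrower classes in which it is required
from almost every time.

\begin{definition}
  Let $\alpha=1$ and let $O$ be relatively open in $[0,T)\times\Omega$.
  A Leray--Hopf solution of~\eqref{eq:nse}, with pressure $p$, is
  suitable in $O$ if for every $0\leq\varphi\in C^\infty_c(O)$ the
  integrals in~\eqref{eq:lei} converge absolutely and~\eqref{eq:lei}
  holds. It is suitable up to the initial time if one can take
  $O=[0,\tau)\times\Omega$ for some $\tau>0$.
\end{definition}
Choosing $\varphi$ equal to $x_i+c$ near a given point, for
$i=1,\dots,n$, one sees that a solution suitable in $O$ belongs to
$L^3_{loc}(O)$. This is the only consequence of suitability that we use.
The local energy inequality for $\alpha<1$, see~\cite{TY}, contains the
same cubic term.

\subsection{Stability of regular fields}
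Every regular field $U$ is a Leray--Hopf solution, satisfying the energy
equality, with the force
\begin{equation*}
  F[U]=\partial_tU+(-\Delta)^\alpha U+N(U).
\end{equation*}
The next lemma is the usual weak-strong estimate. We include the proof
because it covers both systems at once.
\begin{lemma}
  \label{lem:stab}
  For every regular field $U$ there is a constant $C_U$ such that each
  Leray--Hopf solution $u$ with data $(u_0,f)$ satisfies
  \begin{equation*}
    \|u-U\|_{\mathcal E}\leq C_U\big(\|u_0-U(0)\|_2
    +\|f-F[U]\|_{L^2(0,T;H^{-\alpha})}\big).
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $z=u-U$. Add the energy inequality for $u$ to the energy equality
  for $U$, and subtract the weak formulation for $u$ tested with $U$.
  This gives
  \begin{multline*}
    \tfrac12\|z(t)\|_2^2+\int_0^t\|\Lambda^\alpha z\|_2^2\,ds\\
    \leq\tfrac12\|z(0)\|_2^2
    +\int_0^t\langle f-F[U],z\rangle-b(u,U)-b(U,u)\,ds.
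  \end{multline*}
  The part of $b(U+z,U)+b(U,U+z)$ which is linear in $z$ is the
  derivative at $\lambda=0$ of $b(U+\lambda z,U+\lambda z)$. It vanishes
  for $z\in H^\infty_\sigma$ by~\eqref{eq:b}, and for
  $z\in H^\alpha_\sigma$ by density. Hence $b(u,U)+b(U,u)=b(z,U)$. We
  conclude by~\eqref{eq:b} and the inequalities of Young and Gronwall.
\end{proof}

\subsection{Steady Euler flows with compact support}
We use the following theorem of Gavrilov~\cite{Gav}; see
also~\cite{CLV}. \emph{There are $G_3\in C_c^\infty(\R^3;\R^3)$, not
  identically zero, and $P_3\in C_c^\infty(\R^3)$ such that
  $\dive G_3=0$, $(G_3\cdot\nabla)\,G_3+\nabla P_3=0$ and
  $G_3\cdot\nabla P_3=0$.}
\begin{lemma}
  \label{lem:steady}
  For every $n\geq2$ there are $G\in C_c^\infty(\R^n;\R^n)$, not
  identically zero, and $P\in C^\infty_c(\R^n)$ with $\dive G=0$ and
  $(G\cdot\nabla)\,G+\nabla P=0$. If $n=3$, then
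  $(\curl G\times G)\times G$ is not identically zero.
\end{lemma}
\begin{proof}
  Multiplying the equation of $G_3$ by $x$ we get
  \begin{equation}
    \label{eq:virial}
    \int_{\R^3}|G_3|^2+3P_3\,dx=0,
  \end{equation}
  so $\min P_3<0$. For $n=3$ take $(G,P)=(G_3,P_3)$. Then
  $\curl G\times G=-\nabla\mathcal B$ with $\mathcal B=P+|G|^2/2$. This
  vector is orthogonal to $G$ and vanishes where $G$ does. So if
  $(\curl G\times G)\times G\equiv0$, then $\mathcal B\equiv0$, which
  contradicts~\eqref{eq:virial}.

  For $n\neq3$ we use Gavrilov's localization. Let $\mathsf J$ be the
  standard complex structure of $\R^{2l}$, and set
  \begin{align*}
    \tilde G&=\mathsf Jy,&\Pi&=\tfrac12|y|^2-1&&\text{if }n=2l,\\
    \tilde G&=(G_3(x),\mathsf Jy),&\Pi&=\tfrac12|y|^2+P_3(x)
    &&\text{if }n=3+2l.
  \end{align*}
  Then $\dive\tilde G=0$, $(\tilde G\cdot\nabla)\,\tilde G=-\nabla\Pi$,
  $\tilde G\cdot\nabla\Pi=0$, and $\{\Pi<0\}$ is bounded and non-empty.
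  Take a non-zero $\chi\in C_c^\infty((\min\Pi,0))$. The pair
  $G=\chi(\Pi)\tilde G$, $P=-\int_\Pi^\infty\chi^2$ has the required
  properties.
\end{proof}

\section{A priori estimates for a thin jet, uniform in its radius}
\label{sec:jet}
In this section $\alpha=1$, $f=0$, $\Omega=\T^n$ and $d=n-1\geq5$. We
write $x=(x_1,y)$ and $u=(u_1,u')$. Our aim is the following result.
\begin{proposition}
  \label{prop:jet}
  Let $U$ be a divergence-free trigonometric polynomial, let $D$ be a
  ball, and let $\eps,\tau,M>0$. There are $t_*\in(0,\tau)$ and a
  regular field $u$ on $[0,t_*]$ such that
  \begin{equation*}
    F[u]=0,\qquad\|u(0)-U\|_2=\sqrt{2\pi}\,\eps,\qquad
    \int_0^{t_*}\int_D|u|^3\,dx\,dt>M.
  \end{equation*}
\end{proposition}

\subsection{The rescaled problem}
After a translation, $D$ contains $\{|x_1|<h,\ |y|<h\}$ for some $h>0$.
Fix $\phi\in C_c^\infty(\{|Y|<1\})$ with $\|\phi\|_{L^2(\R^d)}=1$, and
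then fix $S>0$ such that
\begin{equation}
  \label{eq:S}
  2hS\eps^2\|\phi\|_3^3>M.
\end{equation}
For $0<r<\min\{h,1\}$ we set
\begin{equation*}
  A=\eps r^{-d/2},\qquad\nu=\frac1{Ar^2},\qquad
  \delta=\frac1{Ar}=r\nu,\qquad t_*=\frac SA,
\end{equation*}
and we take the initial datum $u(0)=U+A\phi(y/r)\,e_1$. Its distance
from $U$ in $L^2$ is $\sqrt{2\pi}\,\eps$. Since $d\geq5$, we have
$\nu\to0$ as $r\to0$, and we assume $\nu\leq1$.

We change variables by
\begin{equation}
  \label{eq:scaling}
  s=At,\qquad Y=y/r,\qquad u_1=Av_1,\qquad u'=Ar\,v'.
\end{equation}
Then $Y$ ranges over $\T_r=(\R/2\pi r^{-1}\Z)^d$. From now on
$\nabla=(\partial_1,\nabla_Y)$ and $\dive=\nabla\cdot{}$.
Problem~\eqref{eq:nse} becomes
\begin{equation}
  \label{eq:v}
  \partial_sv-\nu\Delta_rv+\PP_r(v\cdot\nabla v)=0,\qquad\dive v=0,
\end{equation}
where $\Delta_r=r^2\partial_1^2+\Delta_Y$ and
\begin{equation*}
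  \PP_rg=g-(r^2\partial_1q,\nabla_Yq),\qquad\Delta_rq=\dive g .
\end{equation*}

We look for $v$ in the form $v=W+V+z$. Here
\begin{equation*}
  W=\Phi\,e_1,\quad\Phi(s)=e^{\nu s\Delta_Y}\phi,\qquad
  V=\delta\big(rU_1(x_1,rY),\,U'(x_1,rY)\big),
\end{equation*}
so $W$ is an exact solution of~\eqref{eq:v} and $V$ is the image of $U$
under~\eqref{eq:scaling}. The remainder must solve
\begin{equation}
  \label{eq:z}
  \partial_sz-\nu\Delta_rz+Lz
  =-\PP_r(z\cdot\nabla z+V\cdot\nabla z+z\cdot\nabla V)-R,
  \qquad z(0)=0,
\end{equation}
with
\begin{align*}
  Lz&=\PP_r\big(\Phi\,\partial_1z+(z'\cdot\nabla_Y\Phi)\,e_1\big),\\
  R&=\PP_r(V\cdot\nabla W+W\cdot\nabla V)
  +\big(\PP_r(V\cdot\nabla V)-\nu\Delta_rV\big).
\end{align*}

\subsection{Anisotropic norms}
Fix an integer $m>n/2+2$. In this section $\lesssim$ hides constants
depending only on $n$ and $m$. The letter $C$ denotes constants which
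may depend also on $\phi,U,\eps,S$, but never on $r$. On $\T_r$ we use
the spaces $H^j$ and the space $\X$ with norm
\begin{equation*}
  \|a\|_\X^2=r^2\|a\|_2^2+\|\nabla_Ya\|_{H^{m-1}}^2 .
\end{equation*}
\begin{lemma}
  \label{lem:prod}
  We have $\|a\|_\infty\lesssim\|a\|_\X\lesssim\|a\|_{H^m}\lesssim
  r^{-1}\|a\|_\X$. Moreover
  \begin{equation*}
    \|ac\|_Z\lesssim\|a\|_\X\|c\|_Z\qquad
    \text{for }Z=H^{m-1},\ H^m,\ \X .
  \end{equation*}
\end{lemma}
\begin{proof}
  Rescaling the Sobolev inequality on $\T^d$ gives
  $\|a\|_{2d/(d-2)}\lesssim\|\nabla_Ya\|_2+r\|a\|_2$. The Sobolev
  embedding on unit balls then gives $\|a\|_\infty\lesssim\|a\|_\X$. The
  other two comparisons are immediate.

  Mollifying at unit scale, write $a=a_0+a_1$ with
  $\|a_0\|_{W^{m,\infty}}\lesssim\|a\|_\infty$ and
  $\|a_1\|_{H^m}\lesssim\|\nabla_Ya\|_{H^{m-1}}$. The spaces $H^{m-1}$
  and $H^m$ are algebras, with constants independent of $r\leq1$. This
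  proves the product estimate in the first two cases. For $Z=\X$, use
  $\|ac\|_2\leq\|a\|_\infty\|c\|_2$ and apply the case $Z=H^{m-1}$ to
  both terms of $\nabla_Y(ac)$.
\end{proof}

For a vector field $v=\sum_{k\in\Z}v_k(Y)e^{ikx_1}$ and $\rho\geq0$ we
set
\begin{equation*}
  [v_k]^2=\|v_{k,1}\|_{H^m}^2+\|v_k'\|_\X^2,\qquad
  |v|_\rho^2=\sum_k(1+k^2)\,e^{2\rho|k|}\,[v_k]^2,
\end{equation*}
and $|v|_\rho^+=|v|_\rho+|\partial_1v|_\rho+|\nabla_Yv|_\rho$. Thus
$|\cdot|_\rho$ is a Hilbert norm, diagonal in Fourier variables, and
$\|v\|_\infty\lesssim|v|_\rho$. The space $\ell^2$ with weight
$(1+k^2)e^{2\rho|k|}$ is a convolution algebra, uniformly in $\rho\geq0$.
Hence bilinear estimates in the variable $Y$ carry over to these norms.

\begin{lemma}
  \label{lem:proj}
  For every $k$ we have
  $[(\PP_rg)_k]\lesssim[g_k]+\|(\dive g)_k\|_{H^{m-1}}$.
\end{lemma}
\begin{proof}
  Let $\xi\in r\Z^d$ be the frequency in $Y$, and let
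  $\mu=r^2k^2+|\xi|^2$ for $(k,\xi)\neq0$. Since $|k|\leq k^2$, $r\leq1$
  and $r|\xi|\leq|\xi|^2$, we have
  \begin{equation*}
    r^2|k|(1+|\xi|)\lesssim\mu,\qquad r|\xi|+|\xi|^2\lesssim\mu .
  \end{equation*}
  The first inequality bounds $r^2\partial_1q_k$ in $H^m$, and the second
  bounds $\nabla_Yq_k$ in $\X$, by $\|(\dive g)_k\|_{H^{m-1}}$.
\end{proof}

\subsection{The uniform estimate}
\begin{lemma}
  \label{lem:terms}
  There is $\kappa$, depending only on $n,m,\phi$, such that the
  following holds for divergence-free $z$, $s\geq0$ and
  $0\leq\rho\leq1+\kappa S$:
  \begin{align}
    [(Lz)_k]&\leq\kappa(1+|k|)[z_k],\label{eq:e1}\\
    |\PP_r(z\cdot\nabla z)|_\rho&\leq C|z|_\rho|z|_\rho^+,\label{eq:e2}\\
    |\PP_r(V\cdot\nabla z+z\cdot\nabla V)|_\rho&\leq C\delta|z|_\rho^+,
    \label{eq:e3}\\
    |R|_\rho&\leq C\delta.\label{eq:e4}
  \end{align}
\end{lemma}
\begin{proof}
  In each case we use Lemma~\ref{lem:proj}, so we have to bound a vector
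  field and its divergence.

  The function $\Phi$ does not depend on $x_1$, and
  $\|\Phi(s)\|_{H^{m+1}}\leq\|\phi\|_{H^{m+1}}$. By
  Lemma~\ref{lem:prod},
  \begin{equation*}
    [\Phi z_k]\lesssim\|\phi\|_{H^m}[z_k],\qquad
    \|z_k'\cdot\nabla_Y\Phi\|_{H^m}\lesssim\|\phi\|_{H^{m+1}}\|z_k'\|_\X .
  \end{equation*}
  The divergence of $\Phi\,\partial_1z+(z'\cdot\nabla_Y\Phi)e_1$ is
  $2\,\partial_1z'\cdot\nabla_Y\Phi$. This proves~\eqref{eq:e1}.

  All components of $z_k$ are bounded in $\X$ by a multiple of $[z_k]$.
  Hence Lemma~\ref{lem:prod} gives
  $|z\cdot\nabla z|_\rho\lesssim|z|_\rho|z|_\rho^+$. Since $\dive z=0$,
  \begin{equation*}
    \dive(z\cdot\nabla z)=(\dive_Yz')^2+2\,\partial_1z'\cdot\nabla_Yz_1
    +\nabla_Yz':(\nabla_Yz')^T .
  \end{equation*}
  The first and last terms are products in the algebra $H^{m-1}$. The
  middle one is a product of $\partial_1z'\in\X$ and
  $\nabla_Yz_1\in H^{m-1}$. This proves~\eqref{eq:e2}.

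  The field $V$ has a fixed finite number of modes $V_k$. Each $V_k$ is
  $O(\delta)$ in $L^\infty$, and its $Y$-derivatives of any positive
  order are $O(\delta r)$. So multiplication by a component of $V_k$ has
  norm $O(\delta)$ on $H^{m-1}$, $H^m$ and $\X$. By the bound
  $\|a\|_{H^m}\lesssim r^{-1}\|a\|_\X$, multiplication by a component of
  $\nabla_YV_k$ has norm $O(\delta)$ from $\X$ to $H^m$. These two facts
  bound $|V\cdot\nabla z|_\rho$ and $|z\cdot\nabla V|_\rho$ by
  $C\delta|z|_\rho^+$. Both fields have the divergence
  \begin{equation*}
    \partial_1V_1\,\partial_1z_1+\partial_1V'\cdot\nabla_Yz_1
    +\nabla_YV_1\cdot\partial_1z'+\nabla_YV':(\nabla_Yz')^T,
  \end{equation*}
  which is bounded in $H^{m-1}$ in the same way. This
  proves~\eqref{eq:e3}.

  The first part of $R$ is covered by~\eqref{eq:e3} with $z=W$. The
  second part is $A^{-1}$ times the image under~\eqref{eq:scaling} of the
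  fixed trigonometric polynomial $N(U)-\Delta U$. The image of a fixed
  trigonometric polynomial has norm at most $CA^{-1}r^{-d/2}=C/\eps$.
  Since $A^{-1}\leq\delta$, we obtain~\eqref{eq:e4}.
\end{proof}

\begin{lemma}
  \label{lem:z}
  For $r$ small enough, \eqref{eq:z} has a smooth solution on $[0,S]$,
  and $\sup_{s\leq S}\|z(s)\|_\infty\leq C\delta$.
\end{lemma}
\begin{proof}
  Let $z$ first solve a Fourier--Galerkin truncation of~\eqref{eq:z}.
  The truncation is orthogonal for all the norms $|\cdot|_\rho$. Put
  \begin{equation*}
    \rho(s)=1+\kappa(S-s),\qquad E=|z|_{\rho(s)},\qquad
    \mathcal D^2=r^2|\partial_1z|_{\rho(s)}^2+|\nabla_Yz|_{\rho(s)}^2,
  \end{equation*}
  so that $|z|_{\rho(s)}^+\lesssim E+\mathcal D/r$. We take the scalar
  product of~\eqref{eq:z} with $z$ in the norm $|\cdot|_{\rho(s)}$. The
  term produced by $\rho'=-\kappa$ absorbs the part $\kappa|k|$
  of~\eqref{eq:e1}. Therefore
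  \begin{equation*}
    \frac12\frac{d}{ds}E^2+\nu\mathcal D^2\leq\kappa E^2
    +C(E+\delta)\,E\Big(E+\frac{\mathcal D}r\Big)+C\delta E .
  \end{equation*}
  Recall that $\delta=r\nu\leq r\sqrt\nu$. As long as $E\leq r\sqrt\nu$,
  we have
  \begin{equation*}
    C(E+\delta)\frac{E\mathcal D}r\leq2C\sqrt\nu\,E\mathcal D
    \leq\nu\mathcal D^2+C^2E^2 .
  \end{equation*}
  On that time interval $(E^2)'\leq C(E^2+\delta^2)$. Since $E(0)=0$, we
  get $E\leq C\delta=C\sqrt\nu\cdot r\sqrt\nu$. For $r$ small this is at
  most $\frac12r\sqrt\nu$, so the bound holds on all of $[0,S]$.

  For fixed $r$, since $\rho\geq1$, the Galerkin solutions are bounded in
  $L^\infty(0,S;H^m(\T\times\T_r))$. A subsequence converges to a
  solution of~\eqref{eq:z} with the same bounds. After undoing the
  scaling, $W+V+z$ is a solution of~\eqref{eq:nse} with bounded gradient
  and smooth initial datum. Hence it is smooth.
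\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jet}]
  Let $u$ correspond to $v=W+V+z$. It is a regular field on $[0,t_*]$
  with $F[u]=0$, and $t_*<\tau$ for small $r$. By Lemma~\ref{lem:z},
  \begin{equation*}
    \sup_{s\leq S}\|v_1(s)-\phi\|_\infty\leq C(\nu+\delta)\longrightarrow0
    \qquad\text{as }r\to0 .
  \end{equation*}
  Since $A^2r^d=\eps^2$, it follows that
  \begin{equation*}
    \int_0^{t_*}\!\int_D|u|^3\,dx\,dt\geq
    \eps^2\int_0^S\!\int_{-h}^h\int_{|Y|<1}|v_1|^3\,dY\,dx_1\,ds
    \longrightarrow2hS\eps^2\|\phi\|_3^3 .
  \end{equation*}
  By~\eqref{eq:S} the limit exceeds $M$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:data}--\ref{thm:generic}}
\label{sec:proofs}
For an open set $O\subset(0,T)\times\Omega$ let
$I_O(u)=\iint_O|u|^3$. By Fatou's lemma, $I_O$ is lower semicontinuous
with respect to the norm of $L^2((0,T)\times\Omega)$, and hence with
respect to $\|\cdot\|_{\mathcal E}$.

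\begin{proof}[Proof of Theorem~\ref{thm:data}]
  Fix $O=(0,\tau)\times D$ and $M>0$. Let $\mathcal G_{O,M}$ be the
  interior of the set of data $u_0\in L^2_\sigma$ for which every
  Leray--Hopf solution has $I_O(u)>M$.

  Let $\bar u$ be a solution given by Proposition~\ref{prop:jet}. By
  Lemma~\ref{lem:stab} on $[0,t_*]$, all Leray--Hopf solutions with datum
  close to $\bar u(0)$ are close to $\bar u$ on $[0,t_*]$ in the energy
  norm. By lower semicontinuity, $\bar u(0)\in\mathcal G_{O,M}$. Since
  $U$ and $\eps$ are arbitrary, the open set $\mathcal G_{O,M}$ is dense.

  Let $\mathcal G$ be the intersection of these sets over all integers
  $M$, all rational $\tau\in(0,T)$, and all balls with rational centre
  and radius. By Baire's theorem $\mathcal G$ is a dense $G_\delta$ set,
  and~\eqref{eq:initial} holds for $u_0\in\mathcal G$.
\end{proof}

For the forced problem we insert a small vortex into a given flow. Let
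$\mathcal F=L^1(0,T;L^2)\cap L^2(0,T;H^{-\alpha})$. When $n>10\alpha$ we
include the norm of $L^2((0,T)\times\Omega)$ in that of $\mathcal F$.
\begin{lemma}
  \label{lem:insert}
  Let $n>4\alpha$, let $U$ be a regular field, and let
  $O\subset(0,T)\times\Omega$ be open and non-empty. For small $r>0$
  there are regular fields $w_r$, compactly supported in $O$, such that
  as $r\to0$
  \begin{equation*}
    \|F[U+w_r]-F[U]\|_{\mathcal F}\to0,\qquad I_O(U+w_r)\to+\infty .
  \end{equation*}
\end{lemma}
\begin{proof}
  Take $(t_0,x_0)\in O$, and let $X$ solve $\dot X=U(t,X)$,
  $X(t_0)=x_0$. Take $G$ from Lemma~\ref{lem:steady} and a non-zero
  $\theta\in C_c^\infty((0,1))$. Choose $\beta$ with
  \begin{equation*}
    \frac{n+2\alpha}3<\beta<\frac n2,
  \end{equation*}
  which is possible because $n>4\alpha$. If $n>10\alpha$ we can, and do,
  also require $\beta<n/2-\alpha$. Set
  \begin{equation}
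    \label{eq:w}
    w_r(t,x)=r^{-\beta}\,\theta\Big(\frac{t-t_0}{r^{2\alpha}}\Big)\,
    G\Big(\frac{x-X(t)}r\Big),\qquad e_r=r^{n/2-\beta}.
  \end{equation}
  For small $r$ this field is supported in $O$. Its $L^3$ norm cubed is
  $c\,r^{n+2\alpha-3\beta}\to+\infty$, while $U$ is bounded. This gives
  the second assertion.

  Since $(w_r\cdot\nabla)\,w_r$ is a gradient, the difference
  $g_r=F[U+w_r]-F[U]$ equals
  \begin{equation*}
    r^{-\beta-2\alpha}\theta'G+(-\Delta)^\alpha w_r
    +\PP\big((U-U(t,X(t)))\cdot\nabla w_r+w_r\cdot\nabla U\big),
  \end{equation*}
  with $\theta'$ and $G$ evaluated as in~\eqref{eq:w}. The last term is
  $O(e_r)$ in $L^2$, because $U$ is Lipschitz. For the other two we use
  \begin{equation*}
    \|G(\cdot/r)\|_{H^j}\leq Cr^{n/2-j}\qquad\text{for }-1\leq j\leq2 .
  \end{equation*}
  The case $j=-1$ follows from $G_i=\dive(x_iG)$, the case $j=2$ from
  scaling, and the others from interpolation. Hence
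  \begin{equation}
    \label{eq:g}
    \|g_r(t)\|_2\leq Ce_rr^{-2\alpha},\qquad
    \|g_r(t)\|_{H^{-\alpha}}\leq Ce_rr^{-\alpha},
  \end{equation}
  and $g_r$ vanishes outside a time interval of length $r^{2\alpha}$. Its
  norms in $L^1(0,T;L^2)$ and $L^2(0,T;H^{-\alpha})$ are therefore
  $O(e_r)$, and its norm in $L^2((0,T)\times\Omega)$ is
  $O(e_rr^{-\alpha})$. By the choice of $\beta$,
  $\|g_r\|_{\mathcal F}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
  Let $\eta>0$. Let $(O_j)_{j\geq1}$ list a countable base of non-empty
  open subsets of $(0,T)\times\Omega$, each set appearing infinitely
  often. Starting from $U_0=0$, we construct regular fields $U_j$ with
  $U_j(0)=0$ and numbers $\gamma_j\in(0,1/j]$. We write $F_j=F[U_j]$ and
  $C_j=C_{U_j}$.

  Given $U_0,\dots,U_{j-1}$, Lemma~\ref{lem:insert} provides $U_j$ with
  $I_{O_j}(U_j)>j$ and
  \begin{equation*}
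    \|F_j-F_{j-1}\|_{\mathcal F}\leq
    2^{-j}\min\{\eta,\gamma_1/C_1,\dots,\gamma_{j-1}/C_{j-1}\}.
  \end{equation*}
  By lower semicontinuity we then choose $\gamma_j$ so that
  \begin{equation}
    \label{eq:gamma}
    \|u-U_j\|_{\mathcal E}\leq\gamma_j\quad\Longrightarrow\quad
    I_{O_j}(u)>j .
  \end{equation}

  The forces $F_j$ converge in $\mathcal F$ to some $f$ with
  $\|f\|_{\mathcal F}\leq\eta$. Moreover $\|F_i-F_j\|_{\mathcal F}$ for
  $i>j$, and $\|f-F_j\|_{\mathcal F}$, are at most $\gamma_j/C_j$. By
  Lemma~\ref{lem:stab}, $\|U_i-U_j\|_{\mathcal E}\leq\gamma_j$ for $i>j$.
  Thus $U_j$ converges in the energy norm to some
  $u\in C([0,T];L^2_\sigma)$. By~\eqref{eq:b} we can pass to the limit in
  the weak formulation and in the energy equality. So $u$ is a
  Leray--Hopf solution with data $(0,f)$, and 2) holds.

  Again by Lemma~\ref{lem:stab}, any Leray--Hopf solution $\tilde u$ with
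  these data satisfies $\|\tilde u-U_j\|_{\mathcal E}\leq\gamma_j$ for
  all $j$. Hence $\tilde u=u$, which is 1). By~\eqref{eq:gamma},
  $I_{O_j}(u)>j$ for all $j$. Every non-empty open set contains $O_j$ for
  infinitely many $j$, and 3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
  Fix $O=(0,\tau)\times D$ and $M$. As in the proof of
  Theorem~\ref{thm:data}, it is enough to show that the set of pairs
  $(u_0,f)$ for which every Leray--Hopf solution has $I_O(u)>M$ has dense
  interior.

  Pairs with $u_0\in H^\infty_\sigma$ and $f$ a regular field are dense.
  For such a pair, the classical local theory gives a regular solution
  $U$ on some interval $[0,t_*]$ with $t_*<\tau$. Apply
  Lemma~\ref{lem:insert} on $[0,t_*]$, with the open set
  $O_*=(0,t_*)\times D$. Extend $g_r=F[U+w_r]-F[U]$ by zero to
  $[t_*,T]$. Then $(u_0,f+g_r)\to(u_0,f)$, and $I_{O_*}(U+w_r)>M$ for
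  small $r$. By Lemma~\ref{lem:stab} on $[0,t_*]$ and lower
  semicontinuity, $(u_0,f+g_r)$ is an interior point of our set.
\end{proof}

\section{The Hall-MHD system and the proof of Theorem~\ref{thm:hall}}
\label{sec:hall}
Now $n=3$ and $\alpha=1$. We take
$\mathcal F=L^1(0,T;L^2)\cap L^2(0,T;H^{-1})$ and
\begin{equation*}
  I_O(u,B)=\iint_O|(\curl B\times B)\times B|\,dx\,dt .
\end{equation*}
The energy norm controls $B$ and $\curl B$ in $L^2$ in space-time. So
$I_O$ is again lower semicontinuous by Fatou's lemma. We use only regular
fields with zero velocity, for which
\begin{equation*}
  F[(0,B)]=\big(-\PP(\curl B\times B),\
  \partial_tB-\Delta B+\curl(\curl B\times B)\big).
\end{equation*}
\begin{lemma}
  \label{lem:hall}
  Let $B$ be a regular field and let $O$ be open and non-empty. For small
  $r$ there are regular fields $w_r$, compactly supported in $O$, such
  that as $r\to0$
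  \begin{equation*}
    \|F[(0,B+w_r)]-F[(0,B)]\|_{\mathcal F}\to0,\qquad
    I_O(0,B+w_r)\to+\infty .
  \end{equation*}
\end{lemma}
\begin{proof}
  Define $w_r$ and $e_r$ by~\eqref{eq:w}, with $X(t)\equiv x_0$ and
  $4/3<\beta<3/2$. Then $e_r\to0$. Since $\curl w_r\times w_r$ is a
  gradient, the difference of the forces is
  \begin{equation*}
    \big(-\PP K_r,\ \partial_tw_r-\Delta w_r+\curl K_r\big),\qquad
    K_r=\curl B\times w_r+\curl w_r\times B .
  \end{equation*}
  We have $\|K_r\|_2\leq Ce_r/r$ and $\|K_r\|_{H^1}\leq Ce_r/r^2$. So the
  difference satisfies~\eqref{eq:g} with $\alpha=1$, and its norm in
  $\mathcal F$ is $O(e_r)$.

  The support of $w_r$ has measure $O(r^5)$. On it, the Hall flux of
  $B+w_r$ differs from that of $w_r$ by $O(r^{-2\beta-1})$. By the last
  assertion of Lemma~\ref{lem:steady}, there is $c>0$ such that
  \begin{equation*}
    I_O(0,B+w_r)\geq c\,r^{4-3\beta}-Cr^{4-2\beta}\longrightarrow+\infty .
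    \qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
  The proof of Theorem~\ref{thm:force} used only~\eqref{eq:b},
  Lemma~\ref{lem:stab}, the lower semicontinuity of $I_O$, and
  Lemma~\ref{lem:insert}. The first three hold for~\eqref{eq:hall}. We
  repeat the induction with fields $U_j=(0,B_j)$, using
  Lemma~\ref{lem:hall} in place of Lemma~\ref{lem:insert}. The limit is
  the only Leray--Hopf solution for the limit force $(f,g)$. It satisfies
  the energy equality, and $I_O=+\infty$ on it for every non-empty open
  set $O$.
\end{proof}

\end{document}
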